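# Regularity of weakly $n$-harmonic maps and $H$-systems in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weakly $n$-harmonic map from an $n$-dimensional Riemannian manifold into an arbitrary closed manifold is locally $C^{1,\beta}$. The same holds for every $W^{1,n}$ solution of the $H$-system with bounded $H$. This extends the two-dimensional theorems of Hélein and Rivière to all $n\ge3$. Both results follow from one theorem on $n$-Laplace systems whose right-hand side has critical growth and is orthogonal to the derivatives of the solution.

## 1. Introduction

Hélein [H] proved that weakly harmonic maps from surfaces are regular. Rivière [R] extended this to all two-dimensional systems $-\Delta u=\Omega\cdot\nabla u$ with antisymmetric $\Omega\in L^2$, including $H$-systems with bounded $H$.

In dimension $n\ge3$ the conformally invariant operator is $\Delta_nu=\operatorname{div}(|Du|^{n-2}Du)$. The continuity of weakly $n$-harmonic maps and of solutions of $H$-systems have been the two central open problems for this operator; see the survey [SS]. Rivière asked whether antisymmetry remains useful for the $p$-Laplacian. Da Lio and Rivière [DR] answered this on planar domains by constructing conservation laws.

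The best previous results for $n\ge3$ are as follows. The older work is documented in [SS, K].

* **$n$-harmonic maps.** Regularity is known for minimizers (Hardt–Lin), for round spheres (Fuchs, Strzelecki, Mou–Yang) and for homogeneous targets (Toro–Wang). For general targets it is known if $n$ is even and $u\in W^{n/2,2}$ (Miśkiewicz–Petraszczuk–Strzelecki [MPS]), and more generally if $Du$ lies in the Lorentz space $L^{(n,2)}$ (Martino–Schikorra [MS1]).
* **$H$-systems.** Regularity is known for constant $H$ and for conformal solutions (Mou–Yang), under a decay condition on $DH$ (Wang), and for bounded solutions with continuous $H$ (Duzaar–Fuchs; Fusco–Kristensen–Leone–Verde). It is also known if $H$ is Lipschitz and $Du\in L^{(n,n/(n-1))}$ [MS1], or if $H$ is continuous and $u$ has bounded distortion (Kolasiński [K]).
* **Antisymmetric potentials.** Martino–Schikorra [MS2] and Schlagenhauf [S] found discontinuous solutions of $-\Delta_nu=|Du|^{n-2}\Omega\cdot Du$ with antisymmetric $\Omega\in L^n$. So antisymmetry alone cannot settle the two problems, which are recorded as open in [S] and [K].

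We solve both problems by using orthogonality in place of antisymmetry.

**Theorem 1.** *Let $n\ge3$, let $U\subset\mathbb R^n$ be open, and let $u\in W^{1,n}(U,\mathbb R^m)$ satisfy, for some $\Gamma>0$,*
$$
\Delta_nu=f\ \text{ in }\mathcal D'(U),\qquad |f|\le\Gamma|Du|^n,\qquad f\cdot\partial_ju=0\ \text{ a.e.}\quad(1\le j\le n).\tag{1.1}
$$
*Then $u\in C^{1,\beta}_{\rm loc}(U)$. If $U=B_1$ and $\Gamma\|Du\|_{L^n(B_1)}\le\varepsilon_0$, then*
$$
\|Du\|_{C^{0,\beta}(B_{1/2})}\le C\|Du\|_{L^n(B_1)}.
$$
*The positive constants $\beta,\varepsilon_0,C$ depend only on $n,m$. Local Hölder continuity of $Du$ also holds when $\Delta_n$ is the $n$-Laplacian of a locally Lipschitz Riemannian metric on $U$.*

**Corollary 2.** *Let $n\ge 3$ and let $N\subset\mathbb R^m$ be a closed $C^2$ submanifold. On an $n$-dimensional Riemannian manifold, the following $W^{1,n}$ maps have locally Hölder continuous gradient in the interior:*

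1. *weakly $n$-harmonic maps into $N$;*
2. *weak solutions of $-\Delta_nu=H(u)\,\partial_1u\times\dots\times\partial_nu$ with values in $\mathbb R^{n+1}$, where $H$ is any bounded Borel function;*
3. *weak solutions of the Euler–Lagrange system of $\frac1n\int|Du|^n+\int u^*\omega$ among maps into $N$, where $\omega$ is a $C^1$ $n$-form on $N$.*

*Proof.* In case 1, $f=|Du|^{n-2}\operatorname{tr}\mathrm{II}_u(Du,Du)$ is normal to $N$. In case 2, the cross product is orthogonal to its factors. In case 3, $f$ is the normal term of case 1 plus the tangent vector dual to $\pm d\omega(\,\cdot\,,\partial_1u,\dots,\partial_nu)$. So (1.1) holds in each case. ∎

**Plan of the proof.** We say that a measure *controls* $u$ if a Morrey norm of $Du$ decays geometrically, up to an error given by a power of that measure.

* The energy measure controls $u$, with a power strictly better than the natural one, $1/(n-1)$ (§3).
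* This gain lets us cut out the bad set at small cost (§§4–5). We obtain a Pohozaev identity whose error is *superlinear* in the controlling measure (§6). Stationarity is not assumed.
* Blow-up limits solve $\Delta_nv=\sum c(x)\delta_x$. The superlinear error forces all the charges $c(x)$ to vanish (§7).
* Consequently, if $\nu$ controls $u$, so does $\nu/2$. Hence the zero measure controls $u$, which gives regularity (§8).

Several ingredients are borrowed. Radial truncation and comparison with $n$-harmonic functions below the natural exponent are in the spirit of Kuusi–Mingione [KM] and [MS1]. The use of Pohozaev identities on necks goes back to Sacks and Uhlenbeck; see also [DR]. Deriving such identities by convexity is related to work of Degiovanni, Musesti and Squassina. We also use Widman's hole filling and the Lévy–Lions concentration function.

## 2. Notation and quoted results

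Balls are open, $B_r=B(0,r)$, and $tB$ is the concentric dilate of $B$. The mean of $F$ over $B$ is $\langle F\rangle_B$. Constants depend only on $n,m$ unless indicated. Put
$$
X(\xi)=|\xi|^{n-2}\xi,\qquad W(\xi)=|\xi|^{(n-2)/2}\xi,\qquad T_\ell(z)=z\min\{1,\ell/|z|\}.
$$
We write $X$ for $X(Du)$. We use three elementary facts:

* $(X(\xi)-X(\xi')):(\xi-\xi')\ge c|\xi-\xi'|^n$.
* $X:D\big(T_\ell(u-z)\big)\ge0$ for every constant $z$.
* An equation $\operatorname{div}Y=g$ with $Y\in L^{n/(n-1)}$ and $g\in L^1$ can be tested with any map in $W_0^{1,n}\cap L^\infty$.

An *$n$-harmonic function* is an $\mathbb R^m$-valued $W^{1,n}_{\rm loc}$ solution of $\Delta_nh=0$. We quote two results about them.

**(A)** (Uhlenbeck [U]; see [DSV] for the decay estimate.) There is $\beta_0>0$ such that every $n$-harmonic function on $B_r$ satisfies, for $1\le t\le n$ and $0<\tau<1$,
$$
\sup_{B_{r/2}}|Dh|+r^{\beta_0}[Dh]_{C^{0,\beta_0}(B_{r/2})}\le C\langle|Dh|^t\rangle_{B_r}^{1/t},\qquad
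\Phi(h,B_{\tau r})\le C\tau^{\beta_0}\Phi(h,B_r).
$$
Here $\Phi(h,B)=\big\langle|W(Dh)-\langle W(Dh)\rangle_B|^2\big\rangle_B^{1/2}$. The case $t<n$ follows from $t=n$ by the usual interpolation.

**(B)** (Iwaniec–Sbordone [IS]; see also Lewis [L].) There is $p_0\in(n-1,n)$ such that every distributional solution $h\in W^{1,p_0}_{\rm loc}$ of $\Delta_nh=0$ belongs to $W^{1,n}_{\rm loc}$.

Fix the exponents
$$
q=n-\tfrac76,\qquad s=n-\tfrac{13}{12},\qquad \kappa=\frac{n-1}{q},\qquad
\max\Big\{p_0,\frac n\kappa,\frac{n^2}{n+1}\Big\}\le p<n.
$$
Then $q<s<n-1<p$ and $\kappa>1$. For a ball $B$ of radius $r$ set
$$
e(B)=\Big(r^{p-n}\int_B|Du|^p\Big)^{1/p},\qquad a(B)=\sup_{B'\subset B}e(B'),
$$
where the supremum is over balls. A subscript names the map when needed. Both quantities are dilation invariant, and $a(B)\le C\|Du\|_{L^n(B)}$. To pass from bounds on $e$ to bounds on $a$, we use that for $\tau\le\frac12$,
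$$
B'\subset\tau B\quad\Longrightarrow\quad(2\tau)^{-1}B'\subset B.\tag{2.1}
$$
An *$\varepsilon$-solution* is a $W^{1,n}$ solution of (1.1) with $\Gamma=\varepsilon$. The domain is Euclidean until §9.

## 3. The energy controls the solution

**Lemma 3.** *There are $\theta\in(0,\frac1{16})$ and $A_0>0$ with the following properties.*

(a) *Every $n$-harmonic function on $B_1$ satisfies $e_h(B_{2\theta})\le\frac14e_h(B_1)$.*

(b) *If $u$ is a $1$-solution on $B_1$ with $a(B_1)\le A\le A_0$ and $\int_{B_1}|Du|^n\le A^q$, then $e(B_{2\theta})\le A/2$.*

*Proof.* By (A), part (a) holds for all small $\theta$. For (b), let $A>0$ be small and put $K=A^{-1/3}$.

**Step 1: a bounded test field.** For $x\in B_{1/2}$ let $M(x)=\sup_{t\le1/2}\langle|Du|\rangle_{B(x,t)}$. The maximal theorem gives $\int M^p\le CA^p$ and $\int M^n\le CA^q$.

Let $u_t$ be the standard mollification of $u$ at scale $t\le\frac12$, and put $\bar u=u_{1/2}(0)$. At each $x$ with $M(x)<\infty$,
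$$
|Du_t|+|\partial_tu_t|\le C\min\{M,A/t\}\le C\mu(t),\qquad \mu(t):=\frac{M}{1+tM/A}.
$$
Note that $\int_0^t\mu=A\log(1+tM/A)$.

Put $P(V)=I-V\otimes V$. For each $x\in B_{1/2}$ solve, backwards from $t=\frac12$,
$$
\partial_tV=KP(V)\,\partial_tu_t,\qquad V(x,\tfrac12)=K(u_{1/2}(x)-\bar u).
$$
Initially $|V|\le CKA<1$. Since $\partial_t(1-|V|^2)=-2K(1-|V|^2)\,V\cdot\partial_tu_t$, the solution exists for all $t\in(0,\frac12]$, is smooth in $(x,t)$, and satisfies $|V|<1$.

Let $E_j=\partial_jV-KP(V)\partial_ju_t$. The second derivatives of $u_t$ cancel in
$$
\partial_tE_j=K\,DP(V)[\partial_jV]\,\partial_tu_t-K\,DP(V)[\partial_tV]\,\partial_ju_t .
$$
Hence $|\partial_tE|\le CK\mu|E|+CK^2\mu^2$. Also $|E(\frac12)|\le CK^2A\,\mu(\frac12)$.

For small $A$ we have $\exp(CK\int_0^t\mu)\le(1+tM/A)^{1/2}$. Gronwall's inequality therefore gives, for all $t$,
$$
|E|\le CK^2AM+CK^2\int_0^\infty\frac{M^2\,d\tau}{(1+\tau M/A)^{3/2}}\le CK^2AM=CM/K.
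$$
As $t\to0$, the maps $V(\cdot,t)$ converge a.e. and are bounded in $W^{1,n}(B_{1/2})$. Their limit, again called $V$, satisfies a.e.
$$
|V|\le1,\qquad DV=KP(V)Du+E,\qquad|E|\le CM/K.\tag{3.1}
$$
Integrating the bounds on $\partial_tu_t$ and $\partial_tV$ gives
$$
|u-\bar u|+K^{-1}|V|\le CA\log(2+M/A).\tag{3.2}
$$

**Step 2: an almost divergence-free field.** Let $\psi=1-|V|^2$ and $Q=|Du|^2-|V^TDu|^2$. Then $Q\ge\psi|Du|^2$.

Where $f\ne0$, the component of $V$ along $f$ does not contribute to $V^TDu$, by orthogonality. Thus $Q\ge(V\cdot f/|f|)^2|Du|^2$. It follows that
$$
|f\cdot V|\le|Du|^{n-1}Q^{1/2}\le\frac K2|Du|^{n-2}Q+\frac1{2K}|Du|^n.
$$
Test (1.1) with $\eta V$, where $\eta$ is a cutoff in $B_{1/2}$ equal to $1$ on $B_{1/4}$. Since $X:P(V)Du=|Du|^{n-2}Q$, we obtain
$$
K\int_{B_{1/4}}\psi|Du|^n\le C\int_{B_{1/2}}M^{n-1}|V|+\frac CK\int_{B_{1/2}}M^n\le CKA^n+\frac{CA^q}K\le CA^{n-5/6}.
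$$
The second inequality uses (3.2) and $p>n-1$.

By (3.1), $D\psi=-2K\psi V^TDu-2V^TE$. Since $\operatorname{div}(\psi X)=\psi f+XD\psi$, we conclude that
$$
\|\operatorname{div}(\psi X)\|_{L^1(B_{1/4})}\le CA^{n-5/6}.\tag{3.3}
$$

**Step 3: hole filling.** In this step $o(\cdot)$ refers to $A\to0$, uniformly in $u$, with radii fixed. Let
$$
\mathcal G=\{x\in B_{1/2}:M\le A\exp(A^{-1/24})\}.
$$
By (3.2), on $\mathcal G$ we have $|u-\bar u|\le CA^{23/24}$, and $\psi\ge\frac12$ for small $A$. Moreover $|B_{1/2}\setminus\mathcal G|\le C\exp(-pA^{-1/24})$. Since $\int|Du|^n\le1$, Hölder's inequality gives
$$
\int_{B_{1/2}\setminus\mathcal G}|Du|^p=o(A^p).\tag{3.4}
$$

Put $I(r)=\int_{\mathcal G\cap B_r}|Du|^n$ and $\ell=A^{11/12}$. Fix $r\le\frac18$ and let $z$ be the mean of $u$ on $B_{2r}\setminus B_r$. Then $|z-\bar u|\le C_rA$, so $|u-z|<\ell$ on $\mathcal G$ for small $A$.

Test $\operatorname{div}(\psi X)$ with $\eta_rT_\ell(u-z)$, where $\eta_r$ is a cutoff between $B_r$ and $B_{2r}$. By (3.3),
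$$
\begin{aligned}
I(r)&\le\frac Cr\int_{B_{2r}\setminus B_r}|Du|^{n-1}|u-z|+CA^{n+1/12}\\
&\le C\Big(r^{p-n}\int_{B_{2r}\setminus B_r}|Du|^p\Big)^{n/p}+o(A^n).
\end{aligned}
$$
The last step uses the Hölder and Sobolev–Poincaré inequalities and $p\ge n^2/(n+1)$.

In particular $I(\frac18)\le CA^n$. Using (3.4) and Hölder's inequality, we also get $I(r)\le C(I(2r)-I(r))+o(A^n)$, with $C$ independent of $r$. Hence
$$
I(2^{-j})\le(C\vartheta^j+o(1))A^n
$$
for some $\vartheta<1$ and each fixed $j\ge3$. By (3.4), $e(B_{2^{-j}})^n$ satisfies a bound of the same form. Choose $2\theta=2^{-j}$ small, and then choose $A_0$. ∎

The number $\theta$ is now fixed.

**Definition.** A finite, nonnegative, absolutely continuous measure $\nu$ *controls* $u$ on a ball $U$ if
$$
a(\theta B)\le\max\{\tfrac12a(B),\ \nu(B)^{1/q}\}\qquad\text{for all balls }B\subset U.\tag{3.5}
$$
The pair $(u,\nu)$ is *$\varepsilon$-admissible* on $U$ if, in addition, $u$ is an $\varepsilon$-solution and $a(U)\le1$.

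These notions are preserved by restriction to smaller balls. They are also preserved by translations and dilations, with $\nu$ pushed forward. If $\nu$ controls the $\varepsilon$-solution $u$, then $\nu/A^q$ controls the $(A\varepsilon)$-solution $u/A$.

**Corollary 4.** *A $1$-solution with $a(U)\le A_0$ is controlled on $U$ by $|Du|^ndx$.*

*Proof.* Let $B\subset U$ and $A=a(B)$. If $\int_B|Du|^n\ge A^q$, then (3.5) is trivial. Otherwise, for each $B'\subset\theta B$, apply Lemma 3(b) on $(2\theta)^{-1}B'$. ∎

Fix $\alpha>0$ with $\theta^\alpha\ge\frac12$ and $\alpha(n-1)\le\min\{\frac12,n-p\}$. For an admissible pair on $B(x,1)$, iteration of (3.5) gives
$$
\nu(B(x,r))\le r^{\alpha q}\ \text{ for all }r\in[\rho,1]
\quad\Longrightarrow\quad
a(B(x,r))\le Cr^\alpha\ \text{ for all }r\in[\rho,1].\tag{3.6}
$$
Indeed, induction shows $a(B(x,\theta^j))\le2\theta^{j\alpha}$ as long as $\theta^j\ge\rho$.

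## 4. Excision and approximation

We will use each of the next two constructions twice.

**Stopping balls.** Let $\nu$ be absolutely continuous with total mass $\delta$. Let $F\subset\mathbb R^n$ and $\sigma>0$. Define
$$
\varrho(x)=\max\{r\ge0:\nu(B(x,r))\ge r^\sigma\}\le\delta^{1/\sigma}.
$$
Then $\nu(B(x,r))\le r^\sigma$ for $r\ge\varrho(x)$.

Vitali's lemma gives disjoint balls $B^i=B(x_i,r_i)$, with $x_i\in F$ and $r_i=\varrho(x_i)>0$, such that $\varrho=0$ on $F\setminus\bigcup5B^i$. Disjointness gives
$$
\sum r_i^t\le\delta^{t/\sigma}\qquad(t\ge\sigma).\tag{4.1}
$$

**Cutoffs.** Let $u$ solve (1.1) on $U$. Consider countably many balls $B^i$ of radii $r_i$ such that $10B^i\subset U$ and $\sum\big(r_i^{n-1}+e(10B^i)^{n-1}\big)<\infty$.

Choose smooth $\chi_i$ with $1_{5B^i}\le\chi_i\le1_{10B^i}$ and $|D\chi_i|\le1/r_i$, and put $\zeta=\prod_i(1-\chi_i)$. Then $\zeta\in W^{1,1}_{\rm loc}$, $|D\zeta|\le\sum|D\chi_i|$, and
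$$
\operatorname{div}(\zeta X)=\zeta f+XD\zeta,\qquad\int|X||D\zeta|\le C\sum e(10B^i)^{n-1}.\tag{4.2}
$$
Indeed, $\int|X||D\chi_i|\le Ce(10B^i)^{n-1}$, so $(1+|X|)\sum|D\chi_i|$ is integrable. We can therefore pass to the limit from finite products by dominated convergence. Note that $D\zeta=0$ a.e. on $\{\zeta=0\}$.

**Lemma 5.** *Let $(u,\nu)$ be $\varepsilon$-admissible on $B_4$, and put $\delta=\nu(B_4)$. Then*
$$
\Big|\int X:D\phi\Big|\le C(\varepsilon+\delta^\kappa)\|\phi\|_{C^1}\qquad\text{for }\phi\in C_c^\infty(B_1,\mathbb R^m).\tag{4.3}
$$
*Moreover, there is an $n$-harmonic function $h$ on $B_1$ with*
$$
\|Dh\|_{C^{0,\beta_0}(B_1)}\le C,\qquad\int_{B_1}|Du-Dh|^p\le C(\varepsilon^{p/n}+\delta).\tag{4.4}
$$

*Proof.* We may assume that $\varepsilon+\delta$ is small, since otherwise both claims hold with $h=0$. Normalize $\langle u\rangle_{B_4}=0$.

Take the stopping balls for $F=B_3$ and $\sigma=\alpha q$. By (4.1) and (3.6),
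$$
\sum r_i^t\le\delta^\kappa\quad\text{for }t\ge\alpha(n-1),\qquad e(10B^i)\le Cr_i^\alpha .
$$
Let $\zeta$ be the associated cutoff and put $\mathcal B=\bigcup10B^i$. The choice of $\alpha$ gives
$$
\int|X||D\zeta|+\int_{\mathcal B}(|X|+|Du|^p)\le C\sum\big(r_i^{\alpha(n-1)}+r_i+r_i^{n-p}\big)\le C\delta^\kappa.\tag{4.5}
$$

At points of $Z=B_3\cap\{\zeta>0\}$, (3.6) holds at all scales. Summing Poincaré's inequality over dyadic balls gives $|u|\le C$ a.e. on $Z$.

Test (4.2) with $\eta T_\ell(u)$. Here $\ell$ is a constant exceeding this bound, and $\eta$ is a cutoff in $B_3$ equal to $1$ on $B_2$. We get
$$
\int\eta\zeta|Du|^n\le C+C\varepsilon\int\eta\zeta|Du|^n.
$$
Absorbing the last term and using (4.2) again,
$$
\int_{B_2}\zeta|Du|^n\le C,\qquad\|\operatorname{div}(\zeta X)\|_{L^1(B_2)}\le C(\varepsilon+\delta^\kappa).\tag{4.6}
$$
Together with (4.5), this proves (4.3).

Next we choose a good sphere. The radii $R$ with $\big||x_i|-R\big|\le20r_i^{1/2}$ for some $i$ form a set of measure at most $40\delta^\kappa$. For all other radii, $\zeta=1$ on $\partial B_R$. By (4.6), one of these other radii $R\in(\frac32,2)$ gives a trace of $u$ bounded by $C$ in $W^{1,n}\cap L^\infty(\partial B_R)$.

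Let $h$ minimize the $n$-energy in $u+W^{1,n}_0(B_R)$. Comparison with the $1$-homogeneous extension of the trace gives $\int_{B_R}|Dh|^n\le C$, and truncation gives $|h|\le C$. Now (A) gives the first bound in (4.4). It also gives $|Dh(x)|\le C/(R-|x|)$, so
$$
|Dh|\le Cr_i^{-1/2}\quad\text{on }B_R\cap10B^i.\tag{4.7}
$$

Since $|u-h|\le C$ on $Z\cap B_R$, testing with a truncation of $u-h$ and using (4.6) gives
$$
\int_{B_R}\zeta X(Du):D(u-h)\le C(\varepsilon+\delta^\kappa).
$$
The equation for $h$, (4.7), and $\int_{10B^i}|Du|\le Cr_i^{n-1}$ give
$$
\begin{aligned}
-\int_{B_R}\zeta X(Dh):D(u-h)&=\int_{B_R}(1-\zeta)X(Dh):D(u-h)\\
&\le\int_{B_R\cap\mathcal B}|Dh|^{n-1}|Du|\le C\sum r_i^{(n-1)/2}\le C\delta^\kappa .
\end{aligned}
$$
Adding the two estimates, we obtain $\int_{B_R}\zeta|Du-Dh|^n\le C(\varepsilon+\delta^\kappa)$.

Use Hölder's inequality outside $\mathcal B$, and (4.5) and (4.7) on $\mathcal B$. This yields
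$$
\int_{B_1}|Du-Dh|^p\le C(\varepsilon+\delta^\kappa)^{p/n}+C\delta^\kappa.
$$
Since $\kappa p\ge n$, (4.4) follows. ∎

We record a rescaled form. Let $B$ have radius $r$. Suppose $\nu$ controls a $1$-solution $u$ on $4B$, and $a(4B)\le A$. Then some $n$-harmonic function on $B$ satisfies
$$
|Dh|\le\frac{CA}r,\qquad
\langle|Du-Dh|^p\rangle_B^{1/p}\le\frac{CA}r\Big[A^{1/n}+\big(A^{-q}\nu(4B)\big)^{1/p}\Big].\tag{4.8}
$$

## 5. A gradient bound where the measure is thin

**Lemma 6.** *Let $(u,\nu)$ be $1$-admissible on $B_1$, and let $\rho\ge0$. If $\nu(B_r)\le r^s$ for all $r\in[\rho,1]$, then $e(B_r)\le Cr$ for all positive $r\in[\rho,1]$.*

*Proof.* Put $\gamma=1/(24n)$ and $\lambda=1-2\gamma/n$. We first show
$$
a(B_r)\le Cr^\lambda\qquad(\rho\le r\le1).\tag{5.1}
$$
Suppose $r\ge\rho$ and $a(B_r)\le A$. Let $\tau\le\frac18$. For each $B'\subset B_{\tau r}$, apply (4.8) on $B=(8\tau)^{-1}B'$; by (2.1), $4B\subset B_r$. This gives
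$$
a(B_{\tau r})\le C\tau A+C_\tau A\big[A^{1/n}+(A^{-q}r^s)^{1/p}\big].\tag{5.2}
$$
Fix $\tau$ so small that $C\tau\le\frac12\tau^\lambda$ here and $C\tau^{\beta_0}\le\frac12$ in (A).

Let $r_*$ be a small constant. If $\rho>r_*$, then (5.1) is trivial. Otherwise (3.6) gives $a(B_{r_*})\le A_*:=C_1r_*^\alpha$ with $C_1\ge1$.

For $r=\tau^jr_*$ and $A=\tau^{j\lambda}A_*$ we have $A\ge r$. So the bracket in (5.2) is at most $A_*^{1/n}+r_*^{(s-q)/p}$. Choose $r_*$ so that $C_\tau$ times this number is at most $\frac12\tau^\lambda$. Induction on $j$ then proves (5.1).

Now put $r_j=\tau^j/4$, and consider the indices with $r_j\ge\rho$. By (5.1), (4.8) and $s-q=\frac1{12}$, there are $n$-harmonic functions $h_j$ on $B_{r_j}$ with
$$
|Dh_j|\le Cr_j^{\lambda-1},\qquad\langle|Du-Dh_j|^p\rangle_{B_{r_j}}^{1/p}\le Cr_j^{\lambda-1+2\gamma}.\tag{5.3}
$$
We have $p\ge2$, $(\lambda-1)n/2=-\gamma$, and
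$$
|W(\xi)-W(\xi')|\le C(|\xi|+|\xi'|)^{(n-2)/2}|\xi-\xi'|.
$$
Therefore
$$
\langle|W(Dh_j)-W(Dh_{j+1})|^2\rangle_{B_{r_{j+1}}}^{1/2}\le Cr_j^\gamma.
$$
Write $\Phi_j=\Phi(h_j,B_{r_j})$ and $w_j=\langle W(Dh_j)\rangle_{B_{r_j}}$. By (A),
$$
\Phi_{j+1}\le\tfrac12\Phi_j+Cr_j^\gamma,\qquad|w_{j+1}-w_j|\le C(\Phi_j+r_j^\gamma).
$$
Since $\Phi_0+|w_0|\le C$, there is $\beta_1\in(0,\gamma)$ such that
$$
\Phi_j\le Cr_j^{\beta_1},\qquad|w_j|\le C.\tag{5.4}
$$
Thus $\langle|Dh_j|^n\rangle_{B_{r_j}}\le C$. By (5.3), $\langle|Du|^p\rangle_{B_{r_j}}\le C$. Intermediate radii follow by inclusion. ∎

## 6. A Pohozaev identity with superlinear error

Fix $0\le\varphi\in C_c^\infty(1,2)$ with $\int\varphi(t)\,dt/t=1$. Let $\Lambda$ be a large constant, specified below. Define
$$
\mathcal H(x,\xi)=|\xi|^{n-2}\Big|\xi\frac{x}{|x|}\Big|^2-\frac{|\xi|^n}n,\qquad
\mathcal P_u(t)=\int\varphi\Big(\frac{|x|}t\Big)\,\mathcal H\big(x,T_\Lambda(|x|Du)\big)\frac{dx}{|x|^n}.
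$$
For fixed $t$, $\mathcal P_u(t)$ is continuous under $L^p_{\rm loc}$ convergence of $Du$. Also $\mathcal P_{u(t\,\cdot)}(1)=\mathcal P_u(t)$.

We require that $\Lambda\ge|b|$ whenever $b\in\mathbb R^m$ satisfies $e_{b\log|x|}(B_1)\le1$. We also require that $\Lambda$ exceed the constant in (6.2), which does not depend on $\Lambda$.

**Proposition 7.** *There is $\delta_0>0$ with the following property. Let $0<2r\le R$, let $(u,\nu)$ be $1$-admissible on $B_{4R}$, and suppose $\nu(B_{4R}\setminus B_{r/2})\le\delta\le\delta_0$. Then*
$$
|\mathcal P_u(R)-\mathcal P_u(r)|\le C\delta^{(n-1)/s},
$$
*with $C$ independent of $R/r$.*

*Proof.* **Step 1: excision.** Cover $\mathcal A=\{r<|x|<2R\}$ by finitely many annuli $F_l=\{t_l\le|x|\le2t_l\}$ with $t_l\in[r,R]$. Choose them so that the larger annuli $F_l'=\{t_l/2<|x|<4t_l\}$ have bounded overlap.

For each $l$, dilate so that $t_l=2$, and take the stopping balls for $\nu|_{F_l'}$, $F=F_l$ and $\sigma=s$. Lemma 6 applies on $B(x,1)$ for every $x\in F_l$, with $\rho=\varrho(x)$.

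Scale back and collect all these balls. If $\delta_0$ is small, they satisfy
$$
10r_i\le\frac{|x_i|}2,\qquad e(10B^i)\le\frac{Cr_i}{|x_i|},\qquad
\sum\Big(\frac{r_i}{|x_i|}\Big)^{n-1}\le C\sum_l\nu(F_l')^{\frac{n-1}s}\le C\delta^{\frac{n-1}s}.\tag{6.1}
$$
Let $\zeta$ be their cutoff and put $Z=\mathcal A\cap\{\zeta>0\}$. Lemma 6 with $\rho=0$ gives
$$
\langle|Du|\rangle_{B(x,t)}\le C/|x|\qquad(x\in Z,\ 0<t\le|x|/4).\tag{6.2}
$$
In particular, $|x||Du|\le\Lambda$ a.e. on $Z$.

By (6.2) and Poincaré's inequality, $|u(x)-u(y)|\le C|x-y|/|x|$ for Lebesgue points $x,y\in Z$ with $|x-y|\le|x|/20$. Hence, locally in $\mathcal A$, the map $u$ agrees a.e. on $Z$ with a Lipschitz map $w:\mathbb R^n\to\mathbb R^m$.

**Step 2: inner variations on the good set.** Put
$$
S_{jk}=|Du|^{n-2}\partial_ju\cdot\partial_ku-\tfrac1n\delta_{jk}|Du|^n.
$$
We claim that, for each $j$ and each Lipschitz function $\phi$ with compact support in $\mathcal A$,
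$$
\sum_k\int S_{jk}\,\partial_k(\zeta\phi)=0.\tag{6.3}
$$
By linearity we may assume that $\phi\ge0$, and that its support is small enough for one Lipschitz map $w$ to serve.

Put $z=\zeta\phi\in W^{1,1}(\mathbb R^n)$. Then $Dw=Du$ a.e. on $\{z>0\}$, and $Dz=0$ a.e. elsewhere. By (4.2), $\operatorname{div}(zX)=zf+XDz\in L^1$.

Let $w^t=w(\cdot+te_j)-w$. Convexity of $|\xi|^n$ gives
$$
\begin{aligned}
\frac1n\int\big(z(\cdot-te_j)-z\big)|Dw|^n&=\frac1n\int z\big(|Dw+Dw^t|^n-|Dw|^n\big)\\
&\ge\int zX:Dw^t=-\int(zf+XDz)\cdot w^t .
\end{aligned}
$$
Divide by $t$ and let $t\to0$ from both sides. The difference quotients of $z$ converge in $L^1$, and those of $w$ converge boundedly a.e. Hence
$$
\frac1n\int|Du|^n\partial_jz=\int(zf+XDz)\cdot\partial_ju.
$$
Since $f\cdot\partial_ju=0$, this is (6.3).

**Step 3: dilations.** Let $\psi$ be the radial function that vanishes near $0$ and satisfies
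$$
x\cdot D\psi=\varphi(|x|/r)-\varphi(|x|/R).
$$
Then $\psi\in C_c^\infty(\mathcal A)$ and $0\le\psi\le1$. Take $\phi=x_j\psi$ in (6.3) and sum over $j$. Since $S$ is trace free,
$$
\int\zeta\big[\varphi(|x|/r)-\varphi(|x|/R)\big]\mathcal H(x,|x|Du)\frac{dx}{|x|^n}=-\sum_{j,k}\int\psi\,x_jS_{jk}\partial_k\zeta .
$$
Both integrands vanish a.e. outside $Z$. By (6.2), the right side has modulus at most
$$
C\int|x|^{1-n}|D\zeta|\le C\sum(r_i/|x_i|)^{n-1}.
$$
On the left we may insert $T_\Lambda$ without changing the integral. Replacing $\zeta$ by $1$ then changes it by at most $C\sum(r_i/|x_i|)^n$. Now (6.1) finishes the proof. ∎

## 7. Blow-up limits carry no charge

Let $U$ be a ball or $\mathbb R^n$. A *vanishing sequence* on $U$ consists of $\varepsilon_k$-admissible pairs $(u_k,\nu_k)$ on balls $U_k$ such that:

* $\varepsilon_k\to0$ and $\sup_k\nu_k(U_k)<\infty$;
* every compact subset of $U$ lies in $U_k$ for large $k$.

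If $Du_k\to Dv$ in $L^p_{\rm loc}(U)$ and $\nu_k\rightharpoonup\nu$ locally in $U$, we call $(v,\nu)$ a *limit pair*. Then $e_v\le1$ on all balls in $U$. The measure $\nu$ is finite, but it may have atoms.

**Lemma 8.** *Every vanishing sequence has a subsequence converging to a limit pair. Every limit pair satisfies*
$$
\Delta_nv=\sum_xc(x)\delta_x,\qquad|c(x)|\le C\nu(\{x\})^\kappa,\tag{7.1}
$$
*where $C$ depends only on $n,m$.*

*Proof.* Cover a given compact subset of $U$ by finitely many balls $B^l$ of small radius $r$, such that the balls $5B^l\subset U$ have bounded overlap. Lemma 5 gives $n$-harmonic functions $h_{k,l}$ with
$$
\limsup_k\sum_l\int_{B^l}|Du_k-Dh_{k,l}|^p\le Cr^{n-p}\sup_k\nu_k(U_k).
$$
For fixed $r$ and $l$, the sequence $Dh_{k,l}$ is precompact by Arzelà–Ascoli. Since $r$ is arbitrary, $Du_k$ is totally bounded in $L^p$ on the compact set. This proves the first claim.

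For a limit pair, $X(Du_k)\to X(Dv)$ in $L^1_{\rm loc}$. Given a test map $\phi$, cover its support as above, with a subordinate partition of unity whose gradients are at most $C/r$. Apply (4.3) to each piece and let $k\to\infty$. We obtain
$$
\begin{aligned}
\Big|\int X(Dv):D\phi\Big|&\le C\sum_l\nu\big(\overline{4B^l}\big)^\kappa\Big(\sup_{B^l}|\phi|+r\|D\phi\|_\infty\Big)\\
&\le C\int\nu(B(x,9r))^{\kappa-1}\big(|\phi(x)|+r\|D\phi\|_\infty\big)\,d\nu(x).
\end{aligned}
$$
Because $\kappa>1$, the last expression tends to $C\sum_x\nu(\{x\})^\kappa|\phi(x)|$ as $r\to0$. This proves (7.1). ∎

We call $c(x)$ the *charge* at $x$. By (7.1), the charges are absolutely summable. Put $n'=n/(n-1)$.

**Lemma 9.** *There is $k_n>0$ such that every limit pair with $0\in U$ satisfies*
$$
\lim_{t\to0}\mathcal P_v(t)=k_n|c(0)|^{n'}.
$$
*If $U=\mathbb R^n$, then also $\lim_{t\to\infty}\mathcal P_v(t)=k_n\big|\sum_xc(x)\big|^{n'}$.*

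*Proof.* Let $t_j\to0$, respectively $t_j\to\infty$, and put $v_j=v(t_j\,\cdot)$. If $k_j$ grows fast enough, the rescaled maps $u_{k_j}(t_j\,\cdot)$ and their measures form a vanishing sequence on $\mathbb R^n$. Their gradients differ from $Dv_j$ by $o(1)$ in $L^p_{\rm loc}$.

By Lemma 8, along a subsequence $Dv_j\to Dv_\infty$ in $L^p_{\rm loc}(\mathbb R^n)$, and $e_{v_\infty}\le1$ on all balls. Since $\Delta_nv_j=\sum c(x)\delta_{x/t_j}$, we have $\Delta_nv_\infty=c_*\delta_0$. Here $c_*=c(0)$ in the first case and $c_*=\sum c(x)$ in the second. By (B) and (A), $|Dv_\infty|\le C/|x|$.

Choose $b\in\mathbb R^m$ with $|S^{n-1}|\,|b|^{n-2}b=c_*$. Put
$$
v_0=b\log|x|,\qquad w=v_\infty-v_0,\qquad Y=X(Dv_\infty)-X(Dv_0).
$$
Then $\operatorname{div}Y=0$ on all of $\mathbb R^n$, and $|Y|\le C|x|^{1-n}$.

Let $\chi_t$ be a standard cutoff between $B_t$ and $B_{2t}$, and test with $(\chi_R-\chi_r)w$. Since $\int YD\chi_t=0$, we may subtract the mean of $w$ separately on each of the two transition annuli. Monotonicity and Poincaré's inequality give
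$$
\int_{B_R\setminus B_{2r}}|Dw|^n\le C\|Dw\|_{L^n(B_{2r}\setminus B_r)}+C\|Dw\|_{L^n(B_{2R}\setminus B_R)}.
$$
The right side is bounded, so $Dw\in L^n(\mathbb R^n)$. It therefore tends to $0$ as $r\to0$ and $R\to\infty$. Hence $Dw=0$.

It follows that $|b|\le\Lambda$ and
$$
\mathcal P_v(t_j)\to\mathcal P_{v_0}(1)=(1-\tfrac1n)|S^{n-1}|\,|b|^n=k_n|c_*|^{n'}.
$$
The limit does not depend on the subsequence. ∎

**Proposition 10.** *For every limit pair, $v$ is an $n$-harmonic function.*

*Proof.* Let $L$ be the supremum of $|c(x)|/\nu(\{x\})^\kappa$ over all limit pairs and all their atoms. By Lemma 8, $L<\infty$. By (B), it suffices to show that $L=0$.

**Step 1: normalization.** Take a limit pair with an atom, which we place at $0$. Put $A=(2\nu(\{0\}))^{1/q}$. For some small $r_0$ and all large $k$ we have $\nu_k(B_{r_0})\le A^q$. Iterating (3.5), we find a fixed $j$ with
$$
a_{u_k}(B_{\theta^jr_0})\le\max\{2^{-j},A\}=A.
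$$
So $(u_k/A,\nu_k/A^q)$ is a vanishing sequence on this smaller ball. This normalization preserves $|c(0)|/\nu(\{0\})^\kappa$, because $q\kappa=n-1$. We may thus assume $\nu(\{0\})=\frac12$.

Fix a small $\delta>0$; the required smallness depends only on $n,m$. After a further restriction and dilation, all the pairs are defined on $B_1$, and $\nu_k(B_1)\le\frac12+\delta^2$ for large $k$. Extend $\nu_k$ by zero.

**Step 2: the scale at which the atom splits.** By absolute continuity, the function $\rho\mapsto\max_y\nu_k(B(y,\rho))$ is continuous and vanishes at $0$. So for large $k$ there are $\rho_k>0$ and $y_k$ with
$$
\nu_k(B(y_k,\rho_k))=\max_y\nu_k(B(y,\rho_k))=\tfrac12-\delta .
$$
Every ball about $0$ has limiting mass at least $\frac12$. Hence $\rho_k\to0$. Also $y_k\to0$, since otherwise the total mass would be too large.

The maps $u_k(y_k+\rho_k\,\cdot)$ and their measures form a vanishing sequence on $\mathbb R^n$. Let $(v',\nu')$ be a subsequential limit, with charges $c'$. Its total mass is at most $\frac12+\delta^2$, and each of its atoms has mass at most $\frac12-\delta$. By the definition of $L$,
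$$
\Big|\sum_xc'(x)\Big|\le L\big(\tfrac12-\delta\big)^{\kappa-1}\big(\tfrac12+\delta^2\big)\le2^{-\kappa}L\big(1-(\kappa-1)\delta\big).\tag{7.2}
$$

**Step 3: crossing the neck.** The mass of $\nu_k$ outside $B(y_k,\rho_k)$ is at most $2\delta$. Fix $T\ge2$ and $t\le\frac18$. Apply Proposition 7, centred at $y_k$, with $r=T\rho_k$ and $R=t$. Letting $k\to\infty$ gives
$$
|\mathcal P_v(t)-\mathcal P_{v'}(T)|\le C\delta^{(n-1)/s}.
$$
Let $t\to0$ and $T\to\infty$. Lemma 9 and (7.2) yield
$$
\big(2^\kappa|c(0)|\big)^{n'}\le\big(1-(\kappa-1)\delta\big)L^{n'}+C\delta^{(n-1)/s}.
$$
The number $2^\kappa|c(0)|$ is the ratio for the atom we started with, and $C$ is independent of that atom. Taking the supremum gives
$$
(\kappa-1)\,\delta\,L^{n'}\le C\delta^{(n-1)/s}.
$$
Since $s<n-1$, letting $\delta\to0$ gives $L=0$. ∎

## 8. Proof of Theorem 1 for Euclidean domains

**Proposition 11.** *There is $\varepsilon_1>0$ with the following property. If $u$ is a $1$-solution on a ball $U$ with $a(U)\le\varepsilon_1$, and $\nu$ controls $u$, then $\nu/2$ controls $u$.*

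*Proof.* We claim that, for some $\varepsilon_1>0$, every $\varepsilon_1$-admissible pair on $B_1$ with mass at most $2$ satisfies $e(B_{2\theta})\le\frac12$.

If not, Lemma 8 produces a limit pair with $e_v(B_1)\le1$ and $e_v(B_{2\theta})\ge\frac12$. By Proposition 10, $v$ is an $n$-harmonic function. This contradicts Lemma 3(a).

Now let $B\subset U$ and $A=a(B)$. If $\nu(B)/2\ge A^q$, then (3.5) for $\nu/2$ is trivial. Otherwise $(u/A,\nu/A^q)$ is $\varepsilon_1$-admissible on $B$, with mass at most $2$. For each $B'\subset\theta B$, apply the claim on $(2\theta)^{-1}B'$. This gives $a(\theta B)\le A/2$. ∎

Let $u$ satisfy (1.1) on $B_1$ with $\Gamma\|Du\|_{L^n}\le\varepsilon_0$. Replacing $u$ by $\Gamma u$, we may assume $\Gamma=1$. Choose $\varepsilon_0$ so that
$$
A:=a(B_1)\le\min\{A_0,\varepsilon_1,1\}.
$$
We may assume $A>0$.

By Corollary 4 and Proposition 11, the measure $2^{-j}|Du|^ndx$ controls $u$ for every $j$. Letting $j\to\infty$ in (3.5), we see that **the zero measure controls $u$**. Thus $(\tilde u,0)$ is $1$-admissible, where $\tilde u=u/A$.

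Apply Lemma 6, rescaled and with $\rho=0$, on the balls $B(x,\frac14)$ for $x\in B_{3/4}$. It gives $|D\tilde u|\le C$ a.e. on $B_{3/4}$.

With this bound, (5.3) shows that $W(D\tilde u)$ and $W(Dh_j)$ differ by at most $Cr_j^\gamma$ in quadratic mean. Then (5.4) gives
$$
\Phi(\tilde u,B(x,r))\le Cr^{\beta_1}\qquad(x\in B_{5/8},\ r\le\tfrac1{16}).
$$
By Campanato's theorem, $W(D\tilde u)$ is bounded in $C^{0,\beta_1}(B_{1/2})$. The inverse of $W$ is Hölder continuous with exponent $2/n$. So, with $\beta=2\beta_1/n$,
$$
\|Du\|_{C^{0,\beta}(B_{1/2})}\le CA\le C\|Du\|_{L^n(B_1)}.
$$
For a general solution, every point has a neighbourhood of small energy. Dilation invariance gives $u\in C^{1,\beta}_{\rm loc}(U)$. ∎

## 9. Riemannian domains

Let $g$ be a Lipschitz metric. In coordinates put $G=(\det g)^{1/n}g^{-1}$ and $|\xi|_G^2=\xi G:\xi$. The system takes the form (1.1), with a new $\Gamma$ and with $X$ replaced by
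$$
X_G(x,\xi)=|\xi|_G^{n-2}\xi G.
$$
For a ball $B$ of radius $r$, let
$$
d(B)=\sup_B|G-I|+r\operatorname{Lip}(G|_B).
$$
This quantity is dilation invariant and does not increase under restriction. After a linear change of coordinates, it is arbitrarily small on small balls about a given point. We always assume $d\le\frac12$. The proof changes only in the following places.

**Section 3.** Use $Q=|Du|_G^2-|V^TDu|_G^2$. The inequalities for $Q$, the monotonicity of $X_G$, and the sign of $X_G:D(T_\ell(u-z))$ hold as before, up to constants.

**Sections 4 and 5.** Use solutions of $\operatorname{div}X_G(x,Dh)=0$ as comparison functions. On balls centred at $x_0$, define $W(\xi)=|\xi|_{G(x_0)}^{(n-2)/2}\xi$.

Let $h_0$ solve the equation with the constant coefficient $G(x_0)$ on $B=B(x_0,r)$, with the boundary values of $h$. Then $h_0$ satisfies (A), by a linear change of variables. Testing both equations with $h-h_0$ gives
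$$
\int_B|W(Dh)-W(Dh_0)|^2\le Cr\operatorname{Lip}(G)\int_B|Dh|^n.
$$
So $h$ satisfies the decay estimate in (A) with the extra term $C_\tau(r\operatorname{Lip}G)^{1/2}\langle|Dh|^n\rangle_B^{1/2}$. The usual Campanato iteration gives the first estimate in (A), possibly with a smaller exponent. In Lemma 6 the extra term is at most $Cr_j^{1/2-\gamma}\le Cr_j^\gamma$, so (5.4) is unchanged.

**Section 6.** The tensor
$$
S_{jk}=\partial_ju\cdot(X_G)_k-\tfrac1n\delta_{jk}|Du|_G^n
$$
is still trace free. In the difference quotient argument, translating the coefficients adds an error of at most $C\operatorname{Lip}(G)\int\zeta|\phi||Du|^n$ to (6.3). For $\phi=x_j\psi$, (6.2) bounds this by
$$
C\operatorname{Lip}(G)\int_{B_{2R}}|x|^{1-n}dx\le Cd(B_{4R}).
$$
Replacing $S$ by its Euclidean version on the two end annuli also costs at most $Cd(B_{4R})$. Thus Proposition 7 holds with the additional error $Cd(B_{4R})$.

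**Sections 7 and 8.** Add the requirement $d(U_k)\to0$ to the definition of a vanishing sequence. It is preserved by every restriction and rescaling used. The limit equations are then Euclidean, and the additional Pohozaev error disappears as $k\to\infty$. Hence Proposition 11 holds whenever $a(U)$ and $d(U)$ are both small. The argument of §8 then gives local Hölder continuity of $Du$.

This completes the proof of Theorem 1. ∎
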